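# Chern–Mather classes from arbitrary resolutions, and the exact range of Jones's formula in type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jones proved that the Chern–Mather class of a variety is the push-forward of the Chern class of a resolution, provided that the resolution is small and the intersection complex has irreducible characteristic cycle. We prove a formula for equivariant resolutions that replaces both hypotheses by a grading condition on the strata. For Schubert varieties of $a$-step filtrations defined relative to a $b$-step filtration, we show that the irreducibility hypothesis is automatic exactly when $1/a+1/b>1/2$. Grassmannians are the case $a=2$. We also construct type A Schubert varieties with negative local Euler obstruction, and we deduce the open orbit conjecture of Geiss, Leclerc and Schröer.

## 1. Introduction

Varieties are complex, subvarieties are closed and irreducible, and sheaves have complex coefficients. For smooth $Z$, write $c(Z)=c(TZ)\cap[Z]$. Let $c_*$ be MacPherson's transformation, so that the Chern–Mather class is $c_M(X)=c_*(\mathrm{Eu}_X)$.

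The main theorem of Jones [Jo] says that if $\pi:Z\to X$ is a small resolution and $CC(IC_X)$ is irreducible, then
$$c_M(X)=\pi_*c(Z).\tag{J}$$
Put $c_{IH}(X)=(-1)^{\dim X}c_*(\chi(IC_X))$. This class equals $\pi_*c(Z)$ for every small resolution. Thus $c_M(X)=c_{IH}(X)$ is the form of (J) that makes sense for all $X$.

### Previous results

* Irreducibility of $CC(IC_X)$ is known for Schubert varieties in Grassmannians [BFL] and, more generally, in simply laced minuscule spaces [BF, MS2]. It is also known for covexillary Schubert varieties [Si] and for a family of orbit closures of symmetric subgroups [GJL]. Jeon [Je] applied (J) to orthogonal Grassmannians.
* Irreducibility can fail in type A [KSa, VW, W].
* Mihalcea and Singh [MS1] computed the Mather classes of cominuscule Schubert varieties and conjectured that their Euler obstructions are nonnegative. They raised the possibility that this holds in every flag manifold.
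* Droschl [Dr, Theorem 4.2] recently proved that, for the equioriented quiver of type A, a conormal variety with a dense orbit occurs in the characteristic cycle of only one simple equivariant perverse sheaf.

### New results

Let a connected linear algebraic group $H$ act on a smooth variety $M$. Let $\pi:Z\to M$ be proper and equivariant, with $Z$ smooth. There is a unique expansion $\pi_*1_Z=\sum_Y n_Y(\pi)\,\mathrm{Eu}_Y$ over $H$-stable subvarieties $Y$, and therefore
$$\pi_*c(Z)=\sum_Y n_Y(\pi)\,c_M(Y).$$

Let $(x,\xi)$ be a general point of the conormal variety $T^*_Y\subset T^*M$. The *microlocal fibre* is
$$Z_Y=\{z\in\pi^{-1}(x):\ \xi\circ d\pi_z=0\}.$$
Call $Y$ **graded** if, for general $(x,\xi)$, some cocharacter $\lambda$ of $H$ fixes $x$ and satisfies $\xi\circ d\lambda(t)=t\xi$. Call $Y$ **rigid** if $H$ has a dense orbit in $T^*_Y$.

**Theorem 1.** *If $Y$ is graded, then $n_Y(\pi)=\chi(Z_Y)$. Hence, if all $H$-stable subvarieties $Y\subsetneq X$ are graded, every equivariant resolution $\pi:Z\to X$ satisfies*
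$$c_M(X)=\pi_*c(Z)-\sum_{Y\subsetneq X}\chi(Z_Y)\,c_M(Y).\tag{1}$$

Neither smallness nor irreducibility is assumed. For example, (1) applies to all Borel-equivariant resolutions of cominuscule Schubert varieties, because at each fixed point the adjoint torus contains the homotheties of the tangent space.

Say that $(M,H)$ is of **quiver type** if $[M/H]$ is an open substack of the stack of representations of a finite quiver. Examples are representation spaces of arbitrary quivers, and type A partial flag varieties with the action of a parabolic subgroup or of $GL_p\times GL_q$.

**Theorem 2.** *Let $(M,H)$ be of quiver type and let $Y$ be rigid. Then $Y$ is graded, and $IC_Y$ is the only simple equivariant perverse sheaf whose characteristic cycle contains $T^*_Y$.*

*Consequently, for every $H$-stable $X$, the difference $c_{IH}(X)-c_M(X)$ is an integer combination of the classes $c_M(Y')$ of non-rigid $H$-stable subvarieties $Y'\subsetneq X$.*

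A Schubert variety has **type $(a,b)$** if it lies in a variety of flags $0=L_0\subseteq\dots\subseteq L_a=\mathbb C^n$ and is stable under the stabilizer $P$ of a flag $0=F_0\subseteq\dots\subseteq F_b=\mathbb C^n$. The integer $n$ and the dimensions of the subspaces are arbitrary.

**Theorem 3.** *For $a,b\ge2$ the following are equivalent.*

1. *$1/a+1/b>1/2$.*
2. *$CC(IC_X)$ is irreducible for every $X$ of type $(a,b)$.*
3. *$c_M(X)=c_{IH}(X)$ for every $X$ of type $(a,b)$.*

*In this range, (J) holds for every small resolution and formula (1) holds for every $P$-equivariant resolution. Moreover $\mathrm{Eu}_X>0$ on $X$, and $c_M(X)$ is effective.*

Jones's Grassmannian result is the case $a=2$. The new cases are $(3,3)$, $(3,4)$, $(3,5)$ and their transposes. Up to smooth pull-back, they include every type A Schubert variety defined by two rank conditions, covexillary or not. The proof also shows that irreducibility already fails in the two-step flag variety $Fl(4,8;12)$.

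**Theorem 4.** *For $d\ge1$, the complete flag variety of $\mathbb C^n$, with $n=18d^2+15d$, contains a Schubert variety $X$ and a point $x\in X$ such that*
$$\mathrm{Eu}_X(x)=\binom{6d}{3d}(2d+1)^{9d}-\kappa_d .$$
*Here $\kappa_d$ is the Kostka number whose shape is the $3d\times3d$ square and whose content is $(d,\dots,d)$, with $9d$ entries. This Euler obstruction is negative for $d\ge11$, and is at most $-2^{(1/2-o(1))n}$.*

So the nonnegativity of Euler obstructions considered in [MS1] does not extend to type A flag manifolds.

Theorems 1 and 2 also prove the open orbit conjecture [GLS2, Conjecture 18.1], which was known for cluster monomials [KKKO].

**Corollary 5.** *In every symmetric Kac–Moody type, if a component of Lusztig's nilpotent variety has a dense orbit, then its dual semicanonical and dual canonical basis vectors coincide.*

### Credit and scope

Theorem 2 extends Droschl's theorem to all quivers. The doubling construction, the invariant Morse function and the block interchange in §4 appear in [Dr, Lemmas 3.1 and 4.1]. Our proof avoids his use of $p$-adic intertwining operators and of semisimplicity of hyperbolic restriction.

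Identities of the form $n_Y=\chi(Z_Y)$ were conjectured in [L2, GLS1] and proved for the $A_2$ quiver in [DX]. The use of vector bundle resolutions to detect extra components is in the spirit of [VW, W].

We make no claim about $n_Y$ when $Y$ is not graded. The sharpness in Theorem 3 concerns statements 2 and 3. We do not decide whether the existence of a small resolution forces irreducibility for all type A Schubert varieties.

## 2. Standard facts

We use the following facts from [KSc, Chapters V, IX, X] and [Sch].

**(F1) Index formula.** If $CC(K)=\sum m_Y[T^*_Y]$, then $\chi(K)=\sum(-1)^{\dim Y}m_Y\mathrm{Eu}_Y$. If $K$ is perverse, then $m_Y\ge0$ and the singular support $SS(K)$ is the support of $CC(K)$. If $K$ is equivariant, then $SS(K)$ lies in the zero fibre of the moment map. These notions are compatible with smooth pull-back and external products.

**(F2) Normal Morse formula.** Let $\alpha=\sum n_Y\mathrm{Eu}_Y$ and let $(x,\xi)\in T^*_Y$ be general. Let $N$ be a normal slice to $Y$ at $x$, and let $f$ be holomorphic on $N$ with $f(x)=0$ and $df_x=\xi|_N$. Then
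$$n_Y=\alpha(x)-\psi_f(\alpha|_N)(x).$$
Here $\psi_f$ is Euler integration over the Milnor fibre. It commutes with proper push-forward.

**(F3) Morse groups.** Let $E$ be a vector space. Let $\Lambda\subset T^*E$ be closed and conic, and a Lagrangian submanifold near $m=(x,\xi)$. Suppose that $f$ is holomorphic, that $f(x)=0$, and that the graph of $df$ meets $\Lambda$ transversally at $m$. For constructible $K$ with $SS(K)\subset\Lambda$, put
$$\Phi_f^k(K)=H^k(B,B^-;K),\qquad B^-=B\cap\{\operatorname{Re}f<0\},$$
where $B$ is a small open ball about $x$. Then $\Phi^k_f(K)=\Phi^0_f({}^pH^kK)$ naturally. On perverse sheaves $\Phi_f^0$ is exact, and $\Phi^0_f(K)\ne0$ if and only if $m\in SS(K)$.

**(F4) Proper maps.** If $\pi:Z\to M$ is a proper map of smooth varieties, then $SS(R\pi_*\mathbb C_Z)$ is contained in $\{(\pi(z),\xi):\xi\circ d\pi_z=0\}$.

We also use two classical theorems.

**(F5) A'Campo's theorem [AC].** The monodromy of a holomorphic function germ at a critical point on a manifold has Lefschetz number zero. The critical point need not be isolated.

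**(F6) Localization.** For a circle action, the Euler integral of an invariant constructible function equals its integral over the fixed locus. For a bounded equivariant constructible complex, restriction to the fixed locus is an isomorphism on equivariant cohomology in high degrees. The bound depends only on the dimension of the space and the degrees in which the complex lives.

## 3. Proof of Theorem 1

Take a general $(x,\xi)\in T_Y^*$ and a cocharacter $\lambda$ as in the definition of graded. Linearize the action of the circle $\lambda(S^1)$ in a holomorphic chart at $x$. In this chart, let $N$ be a small invariant ball in an invariant linear complement to $T_xY$, and let $f=\xi|_N$.

Apply generic smoothness to the pieces of a stratification of $\pi^{-1}(Y)$. Since $x$ is general, it gives $d\pi(T_zZ)\supset T_xY$ for all $z\in\pi^{-1}(x)$. Thus $\pi^{-1}(N)$ is smooth near $\pi^{-1}(x)$. As $\xi$ kills $T_xY$, the critical points of $g=f\circ\pi$ lying in $\pi^{-1}(x)$ form exactly the set $Z_Y$.

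Let $MF_z$ be the Milnor fibre of $g$ at $z$. By (F2),
$$n_Y(\pi)=\int_{\pi^{-1}(x)}\bigl(1-\chi(MF_z)\bigr)\,d\chi .$$
The integrand vanishes off $Z_Y$. It is circle-invariant because $g(\lambda(t)z)=t\,g(z)$. By (F6), we may therefore integrate over the fixed locus $Z_Y^{S^1}$.

Let $z\in Z_Y^{S^1}$. If $g$ vanishes identically near $z$, then $MF_z$ is empty. Otherwise, choose an invariant Milnor ball. The circle action trivializes the Milnor fibration, because $g$ has weight one. So the monodromy is the identity, and its Lefschetz number is $\chi(MF_z)$. By (F5), this number is zero.

In both cases the integrand equals $1$ at $z$. Hence $n_Y(\pi)=\chi(Z_Y^{S^1})=\chi(Z_Y)$.

For a resolution of $X$ we have $n_X(\pi)=1$, and (1) follows. ∎

## 4. Proof of Theorem 2

Rigidity, gradedness and the multiplicities in characteristic cycles depend only on the quotient stack. Simple perverse sheaves extend from open substacks by intermediate extension. We may therefore assume that
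$$M=E=\bigoplus_{i\to j}\operatorname{Hom}(V_i,V_j),\qquad H=G=\prod_iGL(V_i).$$
Let $\mu$ be the moment map on $T^*E=E\oplus E^*$. Fix $m=(x,\xi)$ in the dense orbit of $T^*_Y$.

### 4.1. Rigid implies graded

The dense orbit is stable under scaling of covectors. Hence
$$\Gamma=\{(g,t)\in G\times\mathbb C^*:\ gx=x,\ \xi\circ g=t\xi\}$$
surjects onto $\mathbb C^*$. The kernel is the unit group of the endomorphism algebra of $m$, viewed as a representation of the doubled quiver. It is therefore connected.

A maximal torus of $\Gamma$ then surjects onto $\mathbb C^*$, and it meets this kernel in a maximal torus of the kernel. An exact sequence of tori splits, and a splitting gives the required cocharacter.

### 4.2. Doubling

We have $\dim Gm=\dim E$, and $\ker d\mu_m$ is the symplectic orthogonal of $T_m(Gm)$. So near $m$ the set $\mu^{-1}(0)$ coincides with the Lagrangian submanifold $Gm$.

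Replace $V$ by $V\otimes\mathbb C^2$, and denote the resulting objects with tildes. Thus $\tilde E=E\otimes\mathrm{Mat}_2$. Put $\tilde m=m\otimes1$. The tangent space to its orbit is $T_m(Gm)\otimes\mathrm{Mat}_2$, which has dimension $\dim\tilde E$. By the same argument, $\tilde\mu^{-1}(0)$ coincides near $\tilde m$ with the Lagrangian submanifold $\tilde G\tilde m$.

Choose a Lagrangian subspace of $E\oplus E^*$ transverse to both $T_m(Gm)$ and $E^*$. It is the graph of a symmetric bilinear form $q$. Define
$$f(x+y)=\xi(y)+\tfrac12q(y,y),$$
$$\tilde f\bigl(x\otimes1+(y_{rs})\bigr)=\sum_r\xi(y_{rr})+\tfrac12\sum_{r,s}q(y_{rs},y_{sr}).$$
The function $\tilde f$ is $GL_2$-invariant. On the diagonal matrices $E\times E$ it restricts to $f\boxplus f$. The tangent space to the graph of $d\tilde f$ is $\operatorname{graph}(q)\otimes\mathrm{Mat}_2$.

Hence (F3) applies to $\tilde f$ and $\tilde\mu^{-1}(0)$ at $\tilde m$. It also applies to $f\boxplus f$ and $\mu^{-1}(0)\times\mu^{-1}(0)$ at $(m,m)$.

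Let $U=SU(2)\subset\tilde G$, and let $S\subset U$ be the diagonal circle. Then $\tilde E^S=E\times E$. The Weyl element $w$ acts on $E\times E$ by the interchange $\sigma$ of the factors.

A complex $K\in D^b_{\tilde G}(\tilde E)$ defines a complex on the Borel construction $\tilde E\times_SEU$. Restrict it to $E\times E\times BS$ and push forward to $E\times E$. Call the result $\mathcal A(K)$, and put
$$\mathcal A^k(K)={}^pH^k\mathcal A(K).$$
In any fixed range of degrees, $EU$ can be replaced by a large sphere, so that $BS$ becomes a complex projective space. The functors $\mathcal A^k$ have three properties.

* They turn distinguished triangles into long exact sequences.
* The cells of $BS$ filter $\mathcal A(K)$ by shifts of the $G\times G$-equivariant complex $K|_{E\times E}$. So $\mathcal A^k(K)$ has singular support in $\mu^{-1}(0)\times\mu^{-1}(0)$.
* The complex on $\tilde E\times_SEU$ is pulled back from $\tilde E\times_UEU$. So $w$ makes $\mathcal A^k(K)$ equivariant for the group $\langle\sigma\rangle$ of order two.

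Now suppose, for a contradiction, that $\mathcal P\not\cong\mathcal Q$ are simple $G$-equivariant perverse sheaves whose singular supports both contain $m$.

### 4.3. A composition factor that cannot occur

**Claim.** *If $K$ is a $\tilde G$-equivariant perverse sheaf and $k\gg0$, then $\mathcal P\boxtimes\mathcal Q$ is not a composition factor of $\mathcal A^k(K)$.*

Take a small $U$-invariant ball $B$ about $x\otimes1$, and define $B^-$ using $\tilde f$. By (F3), $H^*(B,B^-;K)$ is concentrated in degree zero. The pair $(B,B^-)$ is $U$-stable and $BU$ is simply connected. Therefore
$$H^k_S(B,B^-;K)=\Phi^0_{\tilde f}(K)\otimes H^k(BS),$$
with $w$ acting only on the second factor. That factor has dimension at most one, so $w$ acts by a scalar.

By (F6) and (F3), for $k\gg0$ restriction to $E\times E$ gives a $w$-equivariant isomorphism
$$H^k_S(B,B^-;K)\cong\Phi^0_{f\boxplus f}(\mathcal A^k(K)).$$
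By exactness, $w$ acts by a scalar on $\Phi^0_{f\boxplus f}(\mathcal J)$ for every $\langle\sigma\rangle$-equivariant subquotient $\mathcal J$ of $\mathcal A^k(K)$.

Suppose that $\mathcal P\boxtimes\mathcal Q$ is a composition factor of $\mathcal A^k(K)$. It then occurs in a subquotient $\mathcal J$ that is simple as a $\langle\sigma\rangle$-equivariant object. Such a $\mathcal J$ is the sum of a simple perverse subsheaf and its $\sigma$-translate. Since $\mathcal P\boxtimes\mathcal Q\not\cong\mathcal Q\boxtimes\mathcal P$, we get
$$\mathcal J=(\mathcal P\boxtimes\mathcal Q)\oplus(\mathcal Q\boxtimes\mathcal P).$$
Both summands have nonzero Morse group by (F1) and (F3), and $w$ exchanges these two groups. So $w$ does not act by a scalar. This proves the claim.

### 4.4. The same factor must occur

We use Lusztig's induction. Let $\mathcal Z$ be the variety of pairs $(W,y)$, where $y\in\tilde E$ and $W\subset V\otimes\mathbb C^2$ is a $y$-stable graded subspace with the same dimension vector as $V$. The projection $p:\mathcal Z\to\tilde E$ is proper.

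Put $W_0=V\oplus0$, and let $R\subset\tilde G$ be its stabilizer. Then $\mathcal Z=\tilde G\times^R\tilde E_0$, where $\tilde E_0$ consists of the $y$ preserving $W_0$. Pull $\mathcal P\boxtimes\mathcal Q$ back along the diagonal-block map $\tilde E_0\to E\times E$. The result is $R$-equivariant, so it defines a $\tilde G$-equivariant complex $\mathcal K$ on $\mathcal Z$. Put $K=Rp_*\mathcal K$.

The circle $S$ acts on the fibres of $p$ over $E\times E$. By proper base change and (F6), the restriction map from $\mathcal A(K)$ to the $S$-equivariant direct image of $\mathcal K|_{\mathcal Z^S}$ has bounded cone.

The point $W_0$ is an isolated $S$-fixed point of the product of Grassmannians. So $\{W_0\}\times E\times E$ is open and closed in $\mathcal Z^S$. On this subset $\mathcal K$ is $\mathcal P\boxtimes\mathcal Q$. Its $S$-equivariant structure is trivial, because it is perverse and $S$ is connected. This subset therefore contributes the direct summand
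$$(\mathcal P\boxtimes\mathcal Q)\otimes H^*(BS).$$
It follows that $\mathcal P\boxtimes\mathcal Q$ occurs in $\mathcal A^k(K)$ for all large even $k$.

Only finitely many ${}^pH^jK$ are nonzero. By the long exact sequences, there is a $j$ such that $\mathcal P\boxtimes\mathcal Q$ occurs in $\mathcal A^k({}^pH^jK)$ for arbitrarily large $k$. This contradicts the claim.

So at most one simple equivariant perverse sheaf has $m$ in its singular support, and $IC_Y$ is one. The last assertion of Theorem 2 follows by applying $c_*$ to the index formula (F1). ∎

## 5. Proof of Theorem 3

Mather classes of Schubert varieties are linearly independent, since $c_M(Y)=[Y]+{}$lower terms. So statements 2 and 3 are equivalent by (F1).

### 5.1. The range $1/a+1/b>1/2$

Consider the quiver of type $A_{a+b-1}$ with all arrows pointing toward the vertex $a$. A pair of flags is a representation
$$L_1\to\dots\to L_{a-1}\to\mathbb C^n\leftarrow F_{b-1}\leftarrow\dots\leftarrow F_1$$
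in which all maps are injective. This identifies $[Fl/P]$ with an open substack of $[E/G]$.

A point of $\mu^{-1}(0)$ over this open set is a module over the preprojective algebra. By injectivity, its socle is concentrated at the vertex $a$. It therefore lies in the category $\operatorname{Sub}Q_a$ of submodules of sums of copies of the indecomposable injective module $Q_a$.

By [JKS, §§2–4], $\operatorname{Sub}Q_a$ has finitely many indecomposable objects when $\min(a,b)=2$, and when $\min(a,b)=3$ and $a+b\le8$. These are exactly the cases with $1/a+1/b>1/2$.

In these cases $G$ has finitely many orbits on the part of $\mu^{-1}(0)$ in question. So every $P$-stable Schubert variety is rigid. Theorem 2 now gives statement 2, and hence (J). Theorems 1 and 2 together give formula (1).

Finally, by (F1) the values of $\mathrm{Eu}_X$ on $X$ are Kazhdan–Lusztig polynomials evaluated at $1$, so they are positive. The Chern–Schwartz–MacPherson classes of Schubert cells are effective [AMSS]. Hence $c_M(X)$ is effective.

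### 5.2. Slices and a reducibility criterion

Let $\mathbb C^n=C_1\oplus\dots\oplus C_b$, and give each $C_p$ a *level* $h(p)\in\{1,\dots,a\}$. Put
$$F_j=\bigoplus_{p\le j}C_p,\qquad L_i^0=\bigoplus_{h(p)\le i}C_p,\qquad N=\bigoplus_{p<q,\ h(p)<h(q)}\operatorname{Hom}(C_p,C_q).$$
Embed $N$ in $Fl$ by $A\mapsto(1+A)L^0$.

In $\mathfrak{gl}_n$, the space $N$ is a complement to the sum of the stabilizers of $F$ and $L^0$. So it is a normal slice to the orbit $PL^0$. A cocharacter of $P$ contracts $N$ to $L^0$, so the action map $P\times N\to Fl$ is smooth everywhere.

Let $D$ be a smooth connected projective variety, let $\mathcal E\subset D\times N$ be a vector subbundle, and let $\pi:\mathcal E\to N$ be the projection. Theorem 1, applied to $\mathbb C^*$ acting by homotheties, gives
$$n_{\{0\}}(\pi)=\chi\{z\in D:\ \xi|_{\mathcal E_z}=0\}\qquad\text{for general }\xi\in N^*.\tag{2}$$

**Lemma 6.** *Suppose that $\operatorname{rank}\mathcal E=\dim D$ and $n_{\{0\}}(\pi)\ge2$. Suppose also that $\mathcal E$ is the reduced preimage of $N$ under a $P$-equivariant projective morphism $\mathcal Z\to Fl$. Then some $P$-stable Schubert variety has reducible characteristic cycle.*

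*Proof.* Since $P\times N\to Fl$ is smooth, $\mathcal Z_{\rm red}$ is smooth over the open set $PN$. The stabilizers in $P$ of points of $Fl$ are connected. Apply the decomposition theorem over $PN$ and restrict to $N$. This shows that $R\pi_*\mathbb C[2\dim D]$ is a sum of shifts of sheaves $IC_X|_N$, where the $X$ are $P$-stable Schubert varieties.

This complex is self-dual. Its stalk at $0$ is $H^{*+2\dim D}(D)$, which vanishes in positive degrees and is one-dimensional in degree zero. So the skyscraper at $0$ occurs at most once, counting all shifts.

If all the $CC(IC_X)$ were irreducible, no other summand would contribute to $n_{\{0\}}(\pi)$. We would then have $|n_{\{0\}}(\pi)|\le1$, a contradiction. ∎

### 5.3. The range $1/a+1/b\le1/2$

Statement 2 is symmetric in $a$ and $b$, because it concerns $GL_n$-orbits on pairs of flags. Repeated subspaces are allowed in the flags, so a failure persists when $a$ or $b$ increases. It therefore suffices to treat $(4,4)$ and $(3,6)$. In both cases take $\dim C_p=2$ for all $p$.

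**Type $(4,4)$.** This is the Kashiwara–Saito singularity [KSa]. Take the levels $(2,1,4,3)$, so that $N=\operatorname{Hom}(C_1\oplus C_2,C_3\oplus C_4)$.

Let $\mathcal Z$ parametrize flags $L$ together with a line in $L_2\cap F_1$, a line in $L_1\cap F_2$, a hyperplane containing $L_3+F_2$, and a hyperplane containing $L_2+F_3$. Over $N$ this is the bundle
$$\mathcal E=\bigoplus_{p\le2<q}\operatorname{Hom}(C_p/\ell_p,\ell_q)\quad\text{on}\quad D=\prod_{p=1}^4\mathbb P(C_p).$$
Its rank is $4=\dim D$.

A general $\xi$ consists of four isomorphisms $C_q\to C_p$. It kills a fibre exactly when these isomorphisms carry each $\ell_q$ to each $\ell_p$. The solutions correspond to the two eigenlines of the composite around the four-cycle. So $n_{\{0\}}(\pi)=2$ by (2), and Lemma 6 applies.

**Type $(3,6)$.** Take the levels $(2,1,1,3,3,2)$, so that $Fl=Fl(4,8;12)$. Write $C_{23}=C_2\oplus C_3$ and $C_{45}=C_4\oplus C_5$. A point of $N$ is a triple
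$$\alpha:C_1\to C_{45},\qquad\beta:C_{23}\to C_{45},\qquad\gamma:C_{23}\to C_6 .$$
Let $\mathcal Z$ parametrize flags $L$ together with the data in the left column below. The right column describes the same data over $N$.

| Data on $\mathcal Z$ | Over $N$ |
|---|---|
| a line in $L_2\cap F_1$ | a line $\ell_1\subset\ker\alpha$ |
| a plane $W\subset L_1\cap F_3$ and a line in $W\cap F_2$ | a plane $W\subset\ker\beta\cap\ker\gamma$ and a line $\ell_2\subset W\cap C_2$ |
| a hyperplane containing $L_1+F_5$ | a line $\ell_6\subset C_6$ containing $\operatorname{im}\gamma$ |
| a codimension two subspace $I\supset L_2+F_3$ and a hyperplane containing $I+F_4$ | a plane $W'\subset C_{45}$ containing $\operatorname{im}\alpha+\operatorname{im}\beta$, and a 3-space $T\subset C_{45}$ containing $W'+C_4$ |

The pairs $(\ell_2,W)$ and $(T,W')$ each range over a $\mathbb P^2$-bundle on $\mathbb P^1$. Together with $\ell_1$ and $\ell_6$ they form a smooth projective variety $D$ of dimension $8$. The preimage of $N$ is the rank $8$ bundle
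$$\mathcal E=\operatorname{Hom}(C_1/\ell_1,W')\oplus\operatorname{Hom}(C_{23}/W,\ W'\oplus\ell_6).$$

A general $\xi$ is a triple $(\alpha^*,\beta^*,\gamma^*)$ of maps in the opposite directions, with $\beta^*$ invertible. It kills a fibre exactly when
$$\alpha^*W'\subset\ell_1,\qquad\beta^*W'=W,\qquad\gamma^*\ell_6\subset W.$$
Solutions correspond bijectively to planes $W\subset C_{23}$ that meet each of the four planes
$$C_2,\qquad\gamma^*C_6,\qquad\beta^*C_4,\qquad\beta^*(\ker\alpha^*)$$
nontrivially. These planes give four general lines in $\mathbb P^3$, which have exactly two common transversals. So again $n_{\{0\}}(\pi)=2$, and Lemma 6 applies. This proves Theorem 3. ∎

## 6. Proof of Theorem 4

Put $r=9d$. Let $\dim V=6d$, and let $U_1,\dots,U_r$ have dimension $2d+1$. In §5.2, take the blocks $V,U_1,\dots,U_r$ with the levels $1,r+1,r,\dots,2$. Then $n=18d^2+15d$ and $N=\bigoplus_j\operatorname{Hom}(V,U_j)$.

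For $A=(A_j):V\to\bigoplus_jU_j$, the corresponding flag satisfies
$$\dim(L_1\cap F_1)=\dim\ker A,\qquad\dim(L_{r+1-j}\cap F_j)=\dim\ker A_j .$$
Hence
$$X_0=\{A:\ \operatorname{rank}A\le3d,\ \operatorname{rank}A_j\le1\text{ for all }j\}$$
is the intersection of $N$ with a closed $P$-stable set. It is the image of the bundle
$$\mathcal E=\bigoplus_j\operatorname{Hom}(V/W,\ell_j)\quad\text{on}\quad D=Gr(3d,V)\times\prod_j\mathbb P(U_j).$$
The map $\pi:\mathcal E\to X_0$ is birational, because $r\ge3d$.

In particular $X_0$ is irreducible. So $X=\overline{PX_0}$ is a Schubert variety with $X\cap N=X_0$, and $\mathrm{Eu}_X(L^0)=\mathrm{Eu}_{X_0}(0)$. Pulling back to the complete flag variety preserves this number.

We prove that
$$\pi_*1_{\mathcal E}=\mathrm{Eu}_{X_0}+\kappa_d\,1_{\{0\}}.\tag{3}$$
Evaluating (3) at $0$ gives the formula of the theorem, since $\chi(D)=\binom{6d}{3d}(2d+1)^{9d}$.

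**The origin.** A covector $\xi=(\xi_j:U_j\to V)$ kills a fibre of $\mathcal E$ exactly when
$$\xi_j(\ell_j)\subset W\quad\text{for all }j.\tag{4}$$
For injective $\xi_j$, the condition $W\cap\xi_j(U_j)\ne0$ defines a special Schubert variety of class $\sigma_d$ in $Gr(3d,V)$. By Kleiman transversality and the Pieri rule, (4) has $\int\sigma_d^{\,9d}=\kappa_d$ solutions for general $\xi$. So $n_{\{0\}}(\pi)=\kappa_d$ by (2).

**The other strata.** Partition $X_0$ into smooth irreducible pieces $\Sigma_{J,s}$ according to the set $J=\{j:A_j\ne0\}$ and the rank $s$ of $A$. Over each piece, $\pi$ is a fibre bundle with smooth fibres. By (F4), every component of $SS(R\pi_*\mathbb C)$ is therefore the closure of the conormal bundle of a piece.

Fix a piece other than the origin and the open piece, and fix a point $A$ in it. By (F4), it suffices to find one conormal vector at $A$ for which (4) has no solution in $\pi^{-1}(A)$.

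For $j\in J$, write $A_j=e_j\otimes\varphi_j$ with $e_j\in U_j$ and $\varphi_j\in V^*$. Put
$$V'=\ker A,\qquad R=\Bigl\{\rho\in\mathbb C^J:\sum\rho_j\varphi_j=0\Bigr\},\qquad t=\dim R=|J|-s.$$
Choose a general element $(v_j)_{j\in J}$ of $V'\otimes R$. The vectors $v_j$ span a subspace $V''\subset V'$ of dimension $\min(t,6d-s)$. For $j\in J$, choose $\xi_j:U_j\to V'$ with $\xi_j(e_j)=v_j$. For $j\notin J$, choose $\xi_j:U_j\to V$ general.

This $\xi$ is conormal to the piece. Indeed, its value on a tangent vector is
$$\sum_{j\in J}\varphi_j(\xi_j\dot e_j)+\sum_{j\in J}\dot\varphi_j(v_j).$$
The first sum vanishes because each $\varphi_j$ kills $V'$. The second vanishes because, along the locus of rank $s$, the form $\sum\rho_j\dot\varphi_j$ kills $V'$ for every $\rho\in R$.

A solution of (4) over $A$ must satisfy $V''\subset W\subset V'$. It must also satisfy $r-|J|$ general Schubert conditions, each of codimension $d$. There are two cases.

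* Suppose $s=3d$. Then $W=V'$. The piece is not the open one, so $|J|<r$, and a general Schubert condition excludes this single $W$.
* Suppose $1\le s<3d$. Then $\dim V'>3d$, so a solution requires $t\le3d$. In that case $W$ ranges over a Grassmannian of dimension $(3d-s)(3d-t)$. Since $st\le\frac{3d}2(s+t)$, we have
$$(3d-s)(3d-t)\le9d^2-\tfrac{3d}2(s+t)<d\,(r-|J|).$$
By Kleiman's theorem there is no solution.

This proves (3).

**The estimate.** Consider the irreducible $GL_{9d}$-module whose highest weight is the $3d\times3d$ square. By the hook-content formula, its dimension is
$$\prod_{i,j=1}^{3d}\frac{6d+i+j-1}{i+j-1}\ge2^{9d^2}.$$
Its weights have entries between $0$ and $3d$, so there are at most $(3d+1)^{9d}$ of them. Kostka numbers weakly increase as the content decreases in dominance order. Hence the weight $(d,\dots,d)$ has the largest multiplicity, and
$$\kappa_d\ge\Bigl(\frac{2^d}{3d+1}\Bigr)^{9d}.$$
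On the other hand, $\chi(D)\le(4d+2)^{9d}$.

For $d\ge11$ we have $2^d>(3d+1)(4d+2)$, so $\kappa_d>\chi(D)$. The asymptotic bound follows from $9d^2\sim n/2$. ∎

## 7. Proof of Corollary 5

Fix a quiver without loops and a dimension vector. For a word $\mathbf i$ in the vertices, let $e_{\mathbf i}$ be the corresponding monomial in the Chevalley generators of $U(\mathfrak n)$. Let $\pi_{\mathbf i}:Z_{\mathbf i}\to E$ be the projection from the smooth variety of pairs consisting of $x\in E$ and an $x$-stable complete graded flag of type $\mathbf i$. We use three standard descriptions.

* The canonical basis elements $b$ index the simple perverse sheaves $\mathcal P_b$ that occur, up to shift, in the complexes $R\pi_{\mathbf i*}\mathbb C$. The dual canonical vector $b^*$ takes on $e_{\mathbf i}$ the total number of shifted copies of $\mathcal P_b$ in $R\pi_{\mathbf i*}\mathbb C$ [L1].
* The components $\Lambda_b$ of the nilpotent variety are conic Lagrangians. They are indexed by the same set, and $\Lambda_b\subset SS(\mathcal P_b)$ [L1, KSa].
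* The dual semicanonical vector $\rho_b$ takes on $e_{\mathbf i}$ the Euler characteristic of the variety of flags of type $\mathbf i$ that are stable under a general $(x,\xi)\in\Lambda_b$ [L3, GLS1].

Suppose that $\Lambda_b=T^*_Y$ has a dense orbit. At a point $(x,F)$, the image of $d\pi_{\mathbf i}$ is the sum of $\mathfrak g\cdot x$ and the space of representations preserving $F$. The covector $\xi$ kills the first summand because $\mu(x,\xi)=0$. It kills the second exactly when $\xi$ preserves $F$.

So the microlocal fibre is the variety of flags that defines $\rho_b(e_{\mathbf i})$. By Theorem 2, $Y$ is graded, and Theorem 1 gives
$$\rho_b(e_{\mathbf i})=n_Y(\pi_{\mathbf i}).$$
By Theorem 2 again, $\mathcal P_b=IC_Y$ and no other simple summand contributes to $n_Y$. Each copy of $\mathcal P_b[k]$ contributes $(-1)^{k+\dim Y}$.

All these shifts $k$, over all words $\mathbf i$, have the same parity. To see this, note that $Z_{\mathbf i}\times_EZ_{\mathbf j}$ is paved by vector bundles over Bruhat cells of pairs of flags. It therefore has no odd Borel–Moore homology, and so $\operatorname{Ext}^{\rm odd}(R\pi_{\mathbf i*}\mathbb C,R\pi_{\mathbf j*}\mathbb C)=0$. Two copies of $\mathcal P_b$ with shifts of different parity would give a nonzero element of this group.

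The monomials span $U(\mathfrak n)$, so $\rho_b=\pm b^*$.

To fix the sign, filter the nilpotent module $(x,\xi)$ by repeatedly taking a full nonzero isotypic component of the socle of the remaining quotient. For the resulting word $\mathbf i$, the variety of stable flags is a product of complete flag varieties. Hence $\rho_b(e_{\mathbf i})>0$. Since $b^*(e_{\mathbf i})\ge0$, we conclude that $\rho_b=b^*$. ∎
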